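\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bp}{\mathbf p}
\newtheorem{theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}

\title[Geometry of hyperbolic measures]{Geometry of hyperbolic invariant measures and the liftability problem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $C^{1+\alpha}$ map of a compact manifold has a Young structure exactly when it has an ergodic hyperbolic SRB measure, as conjectured by Alves, Dias and Luzzatto. The dimension and the critical set are arbitrary, and the map need not be invertible. More generally, every non-atomic ergodic hyperbolic measure lifts to a first return tower with compact base, chosen from a countable family that depends only on the map.
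\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Background and main definitions}
Finite Markov partitions reduce the ergodic theory of a uniformly hyperbolic system to that of a subshift. Young \cite{Y} found a substitute for non-uniformly hyperbolic systems: one set with product structure, whose pieces come back across it at variable times. Alves, Dias and Luzzatto \cite{ADL} conjectured that such a structure exists if and only if the system is non-uniformly hyperbolic, in the sense of having a suitable invariant measure with non-zero Lyapunov exponents. With Lebesgue measure as reference, they proved this when all exponents are positive, for $C^2$ maps with non-degenerate critical set. Climenhaga, Luzzatto and Pesin \cite{CLP} later proved it for surface diffeomorphisms. Here we prove it for all $C^{1+\alpha}$ maps.

Let $M$ be a compact $d$-dimensional Riemannian manifold without boundary and let $0<\alpha\le1$. The main case is that of a $C^{1+\alpha}$ map $f:M\to M$, but we also allow a closed singular set $\mathcal S$. Put $\varrho(x)=\min\{1,\dist(x,\mathcal S)\}$, with $\varrho\equiv1$ if $\mathcal S=\emptyset$. We assume that $f:M\setminus\mathcal S\to M$ is $C^1$ and that, for some $C_0,\beta\ge 0$, the norm and the $\alpha$-H\"older constant of $Df$ on $B(x,\varrho(x)/2)$ are at most $C_0\varrho(x)^{-\beta}$. Critical points need not belong to $\mathcal S$, and nothing is assumed about them.

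Let $\hat M$ be the space of full orbits $z=(z_k)_{k\in\ZZ}$ in $M\setminus\mathcal S$, with the shift $\hat f$. An invariant probability $\mu$ corresponds to a unique $\hat f$-invariant probability $\hat\mu$. For a diffeomorphism, $\hat M$ is just $M$.

\begin{Definition}
An ergodic invariant probability $\mu$ is \emph{adapted} if $\log\varrho\in L^1(\mu)$; this is automatic if $\mathcal S=\emptyset$. Its Lyapunov exponents then lie in $[-\infty,\infty)$. It is \emph{hyperbolic} if none of them is zero, and \emph{expanding} if all are positive. It is \emph{SRB} if some exponent is positive and $\hat\mu$ has absolutely continuous conditional measures on local unstable manifolds.
\end{Definition}

Fix $u+s=d$ and constants $C>0$, $0<\sigma<1$. A \emph{stable disk} is a closed $C^1$ disk $\gamma^s\subset M$ of dimension $s$ with $\|Df^n|T\gamma^s\|\le C\sigma^n$ for all $n\ge0$. An \emph{unstable disk} is a set $\gamma^u$ of backward orbits $(z_k)_{k\le0}$, parametrized by $z_0$ in a closed $C^1$ disk of dimension $u$, such that each map $z_0\mapsto z_{-n}$ is $C^1$ with derivative bounded by $C\sigma^n$. We write $\leb_{\gamma^u}$ for the volume in the parameter $z_0$.

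An orbit lies on $\gamma^s$ if $z_0\in\gamma^s$, and on $\gamma^u$ if its past belongs to $\gamma^u$. In the latter case $\varphi_k(z)$ denotes the logarithm of the Jacobian of $f$ at $z_k$ along the $k$-th iterate of the tangent space of $\gamma^u$.

\begin{Definition}
Let $\Gamma^u$ and $\Gamma^s$ be $C^1$-compact families of pairwise disjoint unstable and stable disks, with common constants. Suppose that each $\gamma^u$ meets each $\gamma^s$ transversally in exactly one point, interior to both. The set $\Lambda\subset\hat M$ of these intersections is a \emph{Young set} if it is compact and the following hold.
\begin{enumerate}
\item[(Y1)] There are countably many disjoint compact sets $\Lambda_i$, each a union of sets $\Lambda\cap\gamma^s$, and integers $R_i\ge1$, taking each value finitely often. The map $f^{R_i}$ sends each stable disk meeting $\Lambda_i$ into a disk of $\Gamma^s$. For each $\gamma\in\Gamma^u$ there is $\gamma'\in\Gamma^u$ with $\hat f^{R_i}(\Lambda_i\cap\gamma)=\Lambda\cap\gamma'$ and $\hat f^{-R_i}\gamma'\subset\gamma$.
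\item[(Y2)] If $z,z'$ lie on one unstable disk, then $|\varphi_{-k}(z)-\varphi_{-k}(z')|\le C\sigma^k\dist(z_0,z_0')^\alpha$ for $k\ge1$. If $z,z'\in\Lambda$ lie on one stable disk, then $|\varphi_k(z)-\varphi_k(z')|\le C\sigma^k$ for $k\ge0$.
\item[(Y3)] For $\gamma,\gamma'\in\Gamma^u$, the holonomy $\Theta:\Lambda\cap\gamma\to\Lambda\cap\gamma'$ along stable disks is absolutely continuous, with Jacobian $\exp\sum_{k\ge0}(\varphi_k-\varphi_k\circ\Theta)$.
\end{enumerate}
On $\Lambda_i$ we put $R=R_i$ and $F=\hat f^{R_i}$. We call $\Lambda$ a \emph{first return} Young set if $F$ is the first return map of $\Lambda$, at every point which returns. We call $\Lambda$ a \emph{Young structure} if $u\ge1$ and, for $\gamma\in\Gamma^u$, the set $\Lambda\cap\gamma$ has positive volume and $R$ is defined almost everywhere and integrable on it.
\end{Definition}

For diffeomorphisms these are the conditions of \cite{Y}, with integrable return times. For non-invertible maps, unstable disks with different pasts may cross in $M$, which is why we work in $\hat M$.

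\subsection{Geometry of hyperbolic measures}

\begin{theorem}\label{t.main}
A $C^{1+\alpha}$ map $f:M\to M$ admits a Young structure if and only if it has an ergodic hyperbolic SRB measure. In that case it admits a first return Young structure.
\end{theorem}

In the expanding case \cite{ADL} asks for more. A \emph{Gibbs--Markov--Young (GMY) structure} consists of a ball $\Delta$, a partition mod $0$ of $\Delta$ into open sets, and a Lebesgue integrable time $R$ which is constant on each of them. The map $F=f^R$ must send each element diffeomorphically onto $\Delta$, with $\sup\|DF^{-1}\|<1$ and
\[
\log|\det DF(x)/\det DF(y)|\le K\dist(Fx,Fy)^\alpha
\]
for $x,y$ in the same element.

\begin{theorem}\label{t.ball}
A $C^{1+\alpha}$ map $f:M\to M$ admits a GMY structure if and only if it has an ergodic expanding absolutely continuous invariant probability. Every such measure is generated by a GMY structure.
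\end{theorem}

For $\alpha=1$ this gives Theorems 1 and 2 of \cite{ADL} with no hypothesis on the critical set.

\subsection{The liftability problem}
We say that $\mu$ \emph{lifts} to a Young set if there is an $F$-invariant probability $\nu$ with $\int R\,d\nu<\infty$ and
\begin{equation}\label{e.lift}
\hat\mu=\frac1{\int R\,d\nu}\sum_{j\ge0}\hat f^j_*\big(\nu|\{R>j\}\big).
\end{equation}

\begin{theorem}\label{t.lift}
Let $f$ be as above, possibly with singularities. There is a countable family of first return Young sets such that every non-atomic ergodic adapted hyperbolic measure $\mu$ lifts to one of them. If $\mu$ is SRB, then this set is a Young structure and $\mu$ is the measure it generates.
\end{theorem}

Since returns are first returns, the tower is isomorphic to $(\hat f,\hat\mu)$. We obtain no rate for the tail of $R$.

\begin{Remark}
Adaptedness cannot simply be dropped. For the doubling map of the circle, let $\mathcal S$ be the set of $x$ with $\dist(2^kx,0)\ge\dist(x,0)$ for all $k\geq 0$. This closed null set meets every periodic orbit. Lebesgue measure is ergodic and expanding for the restriction of the map to the complement of $\mathcal S$. It lifts to no Young set of this restriction, because each $\Lambda_i$ would contain a periodic orbit.
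\end{Remark}

\subsection{A Young structure implies a hyperbolic SRB measure}\label{s.easy}
This direction is due to Young \cite[Theorem 1]{Y}; for GMY structures see \cite[\S1.4]{ADL}. We recall the argument, since $f$ need not be invertible.

\begin{Lemma}\label{l.folk}
Let $(Y,m)$ be a standard probability space, and let $F$ map each of countably many disjoint sets $Y_i$ bijectively and non-singularly onto $Y$. Suppose that, for all $k$, the Jacobian of $F^k$ varies by a factor at most $K$ on each $k$-cylinder. Let $Y_\infty$ be the set where all iterates are defined, and suppose that itineraries separate its points. If $m(Y_\infty)>0$, then $m(Y_\infty)=1$ and $F$ has an ergodic invariant probability with density bounded away from $0$ and $\infty$.
\end{Lemma}

\begin{proof}
If $\delta=m(Y\setminus\bigcup Y_i)>0$, the domain of $F^k$ has measure at most $(1-\delta/K)^k$. So $\delta=0$, and the rest is the classical theorem of R\'enyi; see \cite[Chapter 4]{A}.
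\end{proof}

Let $\Lambda$ be a Young set with $\leb_\gamma(\Lambda\cap\gamma)>0$. Identify $Y=\Gamma^s$ with $\Lambda\cap\gamma$, and let $m$ be the normalized volume. Then $F$ descends to a map $\bar F$ of $Y$. On a cylinder, $\bar F^k$ is an iterate of $\hat f$ followed by a holonomy. Hence (Y2) and (Y3) bound its distortion, and backward contraction shows that itineraries separate points.

If $\Lambda$ is a Young structure, Lemma~\ref{l.folk} gives an $\bar F$-invariant measure $\bar\nu$. By (Y1), compactness and contraction, each two-sided sequence of indices is the itinerary of exactly one $F$-orbit. So there is a unique $F$-invariant probability $\nu$ projecting to $\bar\nu$, and it is ergodic. The past symbols determine the unstable disk. Conditioned on any finite number of them, the law of the stable disk is at most a fixed multiple of $m$. Therefore $\nu$ has absolutely continuous conditionals on $\Gamma^u$, and \eqref{e.lift} defines an ergodic SRB measure, the measure \emph{generated} by $\Lambda$. It is hyperbolic because $T\gamma^s$ is contracted exponentially and $T\gamma^u$ is expanded exponentially along the return times. Thus Theorem~\ref{t.main} follows from Theorem~\ref{t.lift}.

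\subsection{Technical remarks and overview of the paper}
The closest work is \cite{CLP}, where every hyperbolic measure of a surface diffeomorphism is lifted to a first return tower for some power of the map. From there we take the idea of saturating a piece of a Pesin set by its ``almost returns''; our \emph{links} are a version of these. In \cite{CLP} the resulting branches are nested or disjoint because they lie in a domain bounded by invariant curves of periodic points. The authors identify this as the reason their results are confined to surfaces.

We use no such domain and let the branches overlap. The new observation is that returns near a non-periodic point are far apart in time, and that this forces the overlap of two links to be a link again (Lemma~\ref{l.overlap}). The Markov and first return properties follow.

Countable Markov codings were constructed by Sarig \cite{S} and, in higher dimension, by Ben Ovadia \cite{B1}; Buzzi \cite{Bu} made them injective on large sets. Inducing on a symbol gives a full shift model of a hyperbolic measure, but the rectangles of these codings need not be closed. Their extension to non-invertible maps \cite{ALP} needs polynomial lower bounds on the derivative near the critical set. Ben Ovadia \cite{B2} also characterized the diffeomorphisms having a hyperbolic SRB measure, by a condition on unstable leaves. We do not use these codings.

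For expanding measures, other constructions are in \cite{P,CS}, under non-degeneracy assumptions, and Dobbs \cite{D} treats flat critical points in dimension one. When $\mathcal S\ne\emptyset$, our regularity assumption differs from those of \cite[Theorems 3 and 4]{ADL}, and we do not claim to contain those two statements.

Section~\ref{s.charts} sets up charts. Section~\ref{s.domain} defines $\Lambda$ by a shadowing argument in the spirit of Katok \cite{K}. Section~\ref{s.markov} proves Theorem~\ref{t.lift}, and Section~\ref{s.ball} proves Theorem~\ref{t.ball}.

\section{Non-uniform hyperbolicity and charts}\label{s.charts}

Write $v=(a,b)\in\RR^u\times\RR^s$, let $|v|$ be the larger of the Euclidean norms of $a$ and $b$, and let $\mathbb B=\{|v|\le1\}$. Given $0<\chi\le1$, put
\[
\varepsilon=\frac{\alpha^2\chi}{10^4},\qquad \tau=4\varepsilon,\qquad \kappa=\frac{20\varepsilon}{\alpha},\qquad \lambda=2\kappa=\frac{\alpha\chi}{250}.
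\]
Fix $\iota\le1/4$, small in terms of $M$, $C_0$ and $\beta$. All exponential maps below are then used on balls where they are $2$-bi-Lipschitz.

\begin{Definition}
Let $\ell\ge1$. A \emph{frame} $\bx$ is an orbit $x\in\hat M$ together with linear isomorphisms $L_k:\RR^d\to T_{x_k}M$, $k\in\ZZ$. We write $\Phi_k=\Phi_k^{\bx}=\exp_{x_k}\circ L_k$ and $f_k=\Phi_{k+1}^{-1}\circ f\circ\Phi_k$, and require:
\begin{enumerate}
\item[(F1)] $\|L_k\|\le\iota\varrho(x_k)^{\beta+1}$ and $\|L_k^{-1}\|\le\ell e^{\varepsilon|k|}$;
\item[(F2)] $Df_k(0)=A_k^u\oplus A_k^s$, with $\|(A^u_k)^{-1}\|\le e^{-2\chi}$ and $\|A^s_k\|\le e^{-2\chi}$;
\item[(F3)] the $\alpha$-H\"older constant of $Df_k$ on $\mathbb B$ is at most $1$.
\end{enumerate}
The set of frames is denoted by $\mathcal F(u,\chi,\ell)$.
\end{Definition}

By (F1), $f_k$ is defined on $\mathbb B$, $\|Df_k(0)\|\le\ell e^{\varepsilon|k+1|}$, and each $\varrho(x_k)$ is bounded below independently of the frame. All the conditions are closed, so $\mathcal F(u,\chi,\ell)$ is compact and metrizable in the product topology. The block $A_k^s$ may be singular.

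\begin{Proposition}\label{p.frames}
Let $\mu$ be ergodic, adapted and hyperbolic, with $u$ positive exponents and none in $[-4\chi,4\chi]$. Then $\hat\mu$-almost every orbit carries a frame in $\mathcal F(u,\chi,\ell)$ for some integer $\ell$.
\end{Proposition}

\begin{proof}
Since $\log^+\|Df\|$ is integrable, the semi-invertible Oseledets theorem \cite[Theorem 4.1]{FLQ} applies over $(\hat f,\hat\mu)$. It gives a measurable splitting $T_{x_0}M=E^u_x\oplus E^s_x$ with $DfE^u_x=E^u_{\hat fx}$ and $DfE^s_x\subset E^s_{\hat fx}$, the two spaces carrying the positive and the negative exponents respectively. The function $\log|\det Df|_{E^u}|$ has integrable positive part and finite Birkhoff averages, so it is integrable. Hence $\log^+\|(Df|E^u)^{-1}\|$ is integrable too. The usual Lyapunov norms
\[
\|v\|_*^2=\sum_{n\ge0}e^{6\chi n}\|Df^nv\|^2\ \text{ on }E^s,\qquad
\|v\|_*^2=\sum_{n\ge0}e^{6\chi n}\|(Df^n|E^u)^{-1}v\|^2\ \text{ on }E^u
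\]
are therefore finite. In these norms $Df|E^s$ and $(Df|E^u)^{-1}$ contract by $e^{-3\chi}$.

Let $c^s(x)$ and $c^u(x)$ be the maxima of $\|v\|_*/\|v\|$ on the two spaces, and let $c(x)$ be the norm of the projection onto $E^u_x$ along $E^s_x$. (We ignore quantities attached to a trivial space.) Then
\[
\frac{c^s}{c^s\circ\hat f}\le1+e^{3\chi}\|Df\|,\qquad
\frac{c^u}{c^u\circ\hat f}\le\|Df\|,\qquad
\frac{c}{c\circ\hat f}\le\|Df\|\,\|(Df|E^u)^{-1}\|.
\]
If $\psi$ is finite and $(\psi-\psi\circ\hat f)^+$ is integrable, then $\psi\circ\hat f^k/k\to0$ almost everywhere as $|k|\to\infty$. Indeed, the Birkhoff averages of $\psi-\psi\circ\hat f$ converge almost everywhere in both time directions, and they tend to zero in probability. So $c^s$, $c^u$ and $c$ are subexponential along almost every orbit, and by adaptedness so is $1/\varrho$.

Along such an orbit, let $L'_k$ map $\RR^u$ and $\RR^s$ isometrically onto $E^u$ and $E^s$ with their Lyapunov norms. Then $\|L_k'\|\le2$ and $\|(L'_k)^{-1}\|$ is subexponential. Set $L_k=te^{-\varepsilon|k|/2}L_k'$. Condition (F2) holds. The H\"older constant of $Df_k$ is at most $t^\alpha e^{-\alpha\varepsilon|k|/2}$ times a subexponential sequence. Thus (F1) and (F3) hold if we take $t$ small and then $\ell$ large.
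\end{proof}

We now record the graph transform estimates that we need. Fix $\eta>0$ small in terms of $\chi$. A map $g:\mathbb B\to\RR^d$ is \emph{admissible} if $|g(0)|\le\eta$, the $\alpha$-H\"older constant of $Dg$ is at most $1$, and $\|Dg-A^u\oplus A^s\|\le\eta$ for some linear maps with $\|(A^u)^{-1}\|,\|A^s\|\le e^{-3\chi/2}$. A \emph{trajectory} of a sequence $(g_k)$ is a sequence $v_k\in\mathbb B$ with $g_k(v_k)=v_{k+1}$.

\begin{Lemma}\label{l.graph}
Let $(g_k)$ be admissible. The following hold with $C=C(\chi,\alpha,d)$.
\begin{enumerate}
\item[(a)] Trajectories on $[m,n]$ satisfy $|v_k|\le e^{-\chi}$ for $m<k<n$, and
\[
|v_k-v_k'|\le\max\{e^{-\chi(k-m)}|v_m-v_m'|,\ e^{-\chi(n-k)}|v_n-v_n'|\}.
\]
\item[(b)] There is exactly one trajectory on $\ZZ$, and $|v_k|\le C\sup_ie^{-\chi|k-i|}|g_i(0)|$.
\item[(c)] The initial points of trajectories on $[0,\infty)$ form a graph $W^s$ over the unit ball of $\RR^s$. Trajectories on $(-\infty,n]$ are determined by their endpoints, which form a graph $W^u_n$ over the unit ball of $\RR^u$. These graphs are $C^1$, have slope at most $1/2$, and depend continuously on $(g_k)$ in the $C^1$ topology. Distances and tangent vectors contract by $e^{-\chi}$ at each step, forward along $W^s$ and backward along $W^u_n$.
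\item[(d)] Along two trajectories, iterate the graphs of linear maps $S_k,S'_k:\RR^u\to\RR^s$ of norm at most $1/2$. The bound $1/2$ persists, and
\[
\|S_{k+1}-S'_{k+1}\|\le e^{-\chi}\|S_k-S_k'\|+C|v_k-v_k'|^\alpha .
\]
The logarithms of the two Jacobians of $g_k$ on these planes, read in the coordinate $a$, differ by at most $C(\|S_k-S_k'\|+|v_k-v_k'|^\alpha)$. The tangent planes of $W^u_n$ are uniformly $\alpha$-H\"older.
\end{enumerate}
\end{Lemma}

\begin{proof}
This is the Hadamard--Perron theorem \cite[\S6.2]{KH}. We indicate why it needs neither invertibility nor an upper bound on $A^u$. Write $g_k=A_k^u\oplus A_k^s+(h_k^u,h_k^s)$, where $h_k$ is $\eta$-Lipschitz. Trajectories are the solutions of
\[
a_k=(A^u_k)^{-1}\big(a_{k+1}-h_k^u(v_k)\big),\qquad b_{k+1}=A_k^sb_k+h^s_k(v_k).
\]
The right-hand sides have norm at most $e^{-\chi}$. With the first $b$ and the last $a$ prescribed, when they exist, these formulas define a contraction, both in the supremum norm and in each norm $\sup_ke^{-\chi|k-i|}|v_k|$. This gives (b) and the graphs in (c). The linearized equations give their tangent planes and continuity.

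The cone $|b|\le|a|$ is forward invariant for differences of trajectories and for tangent vectors. Inside it they expand by $e^\chi$, and while outside it they contract by $e^{-\chi}$. This gives (a) and the contraction in (c). Finally, if $Dg_k(v_k)$ has blocks $D_{ij}$, then
\[
S_{k+1}=(D_{21}+D_{22}S_k)(D_{11}+D_{12}S_k)^{-1},\qquad\|(D_{11}+D_{12}S_k)^{-1}\|\le e^{-\chi},
\]
and the Jacobian is $|\det(D_{11}+D_{12}S_k)|$. Subtracting the formulas for the two trajectories gives (d).
\end{proof}

\section{Choice of inducing domain}\label{s.domain}

Fix a frame $\bp\in\mathcal F=\mathcal F(u,\chi,\ell)$ such that $p_0$ is not periodic, and put $\theta=1/(4\ell)$. We shall choose first a small $r>0$, and then a small closed neighbourhood $\mathcal A$ of $\bp$ in $\mathcal F$, with $\dist(x_0,p_0)\le\theta r$ for $\bx\in\mathcal A$. As $p_0$ is not periodic, there are integers $N=N(r)\to\infty$ as $r\to0$ such that
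\begin{equation}\label{e.short}
\text{no point of }\overline B(p_0,2r)\text{ returns to this ball in fewer than }N\text{ iterates.}
\end{equation}
We may assume $e^{-\lambda N}\le\theta$. The notation $\lesssim$ hides constants depending only on $M,\alpha,\chi,\ell$.

\begin{Definition}
A \emph{link} is a triple $(\bx,\by,n)$, with $\bx,\by\in\mathcal A$ and $n\ge1$, such that
\begin{equation}\label{e.link}
\dist(x_k,y_{k-n})\le re^{-\lambda\min\{k,n-k\}}\qquad(0\le k\le n).
\end{equation}
A \emph{chain} is a non-empty set of integers, called \emph{cuts}, with an incoming frame $\by^t\in\mathcal A$ and an outgoing frame $\bx^t\in\mathcal A$ at each cut $t$. We require $(\bx^t,\by^{t'},t'-t)$ to be a link whenever $t<t'$ are consecutive cuts.
\end{Definition}

A chain may have a first or a last cut. By \eqref{e.short}, every link has $n\ge N$. Given a chain, attach each $k\in\ZZ$ to the nearest cut $t$, choosing the earlier one in case of a tie, and put $j=j(k)=|k-t|$. For $v=(a,b)\in\mathbb B$ define
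\[
\Psi_k(v)=\begin{cases}
\Psi(v):=\Phi_0^{\bp}(rv)&\text{if }k=t,\\
\Phi^{\bx^t}_j(re^{-\kappa j}v)&\text{if }k>t,\\
\Phi^{\by^t}_{-j}\big(re^{-(\kappa+\tau)j}a,\ re^{-(\kappa-\tau)j}b\big)&\text{if }k<t,
\end{cases}
\]
and let $q_k=\Psi_k(0)$. By (F1), $\Psi_k$ is $r$-Lipschitz, its inverse is $2\ell r^{-1}e^{\lambda j(k)}$-Lipschitz, and
\begin{equation}\label{e.box}
\dist(z,q_k)\le4\theta re^{-\lambda j(k)}\quad\Longrightarrow\quad z\in\Psi_k(\mathbb B).
\end{equation}
An orbit $z$ \emph{shadows} the chain if $z_k\in\Psi_k(\mathbb B)$ for all $k$.

Two chains with a common cut $t$ can be \emph{spliced}, taking the past of one and the future of the other. The charts for $k\le t$ depend only on the past half, and those for $k\ge t$ only on the future half.

\begin{Proposition}\label{p.shadow}
If $r$ is small enough, and then $\mathcal A$ is small enough, the maps $g_k=\Psi_{k+1}^{-1}\circ f\circ\Psi_k$ of every chain are admissible. Each chain is shadowed by a unique orbit $z$, and
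\begin{equation}\label{e.tight}
|\Psi_k^{-1}(z_k)|\le\theta e^{-\lambda j(k)},\qquad\text{hence}\qquad\dist(z_k,q_k)\le\theta re^{-\lambda j(k)}.
\end{equation}
\end{Proposition}

\begin{proof}
We show that $g_k$ is admissible and that $e^{\lambda j(k)}|g_k(0)|$ can be made uniformly as small as we wish. The rest then follows from Lemma~\ref{l.graph}(b), because $j$ is $1$-Lipschitz and $\lambda\le\chi$. There are three kinds of step.

\smallskip
\emph{(1) Steps along one frame.} Here $g_k$ is a map $f_i$ of that frame, composed with diagonal scalings. Thus $g_k(0)=0$, and the blocks in (F2) change by factors between $e^{-\lambda}$ and $e^\lambda$. The H\"older constant of $Dg_k$ is at most
\[
e^\lambda r^\alpha e^{((2+\alpha)\tau-\alpha\kappa)j}\le e^\lambda r^\alpha,
\]
which is less than $\eta/2$ for small $r$.

\smallskip
\emph{(2) Steps from or to a cut.} If $\Psi$ were replaced by $v\mapsto\Phi^{\bx}_0(rv)$, where $\bx$ is the adjacent frame, we would be in case (1). For fixed $r$, the change between these two charts tends to the identity in $C^2$ as $\mathcal A$ shrinks to $\bp$. So $g_k$ is admissible and $g_k(0)$ is arbitrarily small.

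\smallskip
\emph{(3) The middle step of a link.} Let $(\bx,\by,n)$ join the cuts $0$ and $n$. The step goes from $h=\lfloor n/2\rfloor$ to $h+1$. Write $\Phi_k,f_k$ for the objects of $\bx$, and $\Phi'_k,f'_k$ for those of $\by$ with index $k-n$. Put
\[
T=e^{\varepsilon n},\qquad m=\lfloor n/8\rfloor,\qquad\delta=e^{-\alpha\chi m}.
\]
Recall that $n\ge N$ is large when $r$ is small.

Let $w_k=(\Phi_k')^{-1}(x_k)$. For $|k-h|\le2m$, condition \eqref{e.link} gives $|w_k|\lesssim Tre^{-\lambda n/4}$, so $|w_k|\le r$. The maps $v\mapsto r^{-1}f_k'(rv)$ are admissible and have both $w_k/r$ and $0$ as trajectories. By Lemma~\ref{l.graph}(a) and (F3),
\begin{equation}\label{e.mid}
|w_k|\le re^{-\chi m}\quad\text{and}\quad\|Df'_k(w_k)-Df'_k(0)\|\le\delta\qquad\text{for }|k-h|\le m.
\end{equation}

Next we compare the two splittings, as in Brin's proof of their H\"older continuity (see \cite{BP}). Let $P_k=(\Phi_k')^{-1}\circ\Phi_k$ and $Q_k=DP_k(0)$. Then $\|Q_k^{\pm1}\|\lesssim T$ and $Q_{k+1}Df_k(0)=Df_k'(w_k)Q_k$. Take a unit vector of $\RR^s$ at time $h$. Its forward images under the maps $Df_k(0)$ have norm at most $1$. Applying $Q_k$ to them gives vectors $(a_k,b_k)$ of norm $O(T)$, and by \eqref{e.mid}
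\[
|a_k|\le e^{-2\chi}\big(|a_{k+1}|+O(\delta T)\big)\qquad(h\le k<h+m).
\]
Hence $|a_h|\lesssim\delta T$. In the same way, the backward images of a unit vector of $\RR^u$ give $|b_{k+1}|\le e^{-2\chi}|b_k|+O(\delta T)$ for $h-m\le k<h$, and so $|b_h|\lesssim\delta T$. Since $\delta T^2\to0$, we obtain
\[
Q_h=Q^u\oplus Q^s+O(\delta T),\qquad\|Q^u\|,\ \|(Q^u)^{-1}\|,\ \|Q^s\|\lesssim T.
\]

Consider $G=f_h'\circ P_h$ on the ball of radius $\rho=re^{-\kappa h}$, and write $Df_h'(0)=A^u\oplus A^s$. Both $Df'_h(0)$ and the second derivative of $P_h$ are $O(T)$, and $|P_h|\lesssim\delta+T\rho$ on this ball. Therefore
\[
DG=A^uQ^u\oplus A^sQ^s+O\big(T^2(\delta^\alpha+\rho^\alpha)\big).
\]
Moreover $DG$ has H\"older constant $O(T^2)$, and $|G(0)|=|w_{h+1}|\le r\delta$. With $i=n-h-1\in\{h-1,h\}$, the map we need is
\[
g_h(v)=\rho^{-1}e^{\kappa(i-h)}\,(e^{\tau i}I_u\oplus e^{-\tau i}I_s)\,G(\rho v),
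\]
and $e^{\tau i}$ is comparable to $T^2$.

Thus $Dg_h$ is close to a block diagonal map whose stable block and inverse unstable block are $O(T^{-1})$. The error and the H\"older constant of $Dg_h$ are $O(T^4(\delta^\alpha+\rho^\alpha))$. This is $O(T^{-6})$, because $\delta^\alpha$ and $\rho^\alpha$ are both $O(T^{-10})$. Finally,
\[
e^{\lambda h}|g_h(0)|\lesssim e^{(\lambda+\kappa)n/2}T^2\delta\le e^{\lambda n}\delta.
\]
All these bounds tend to zero as $n\to\infty$, uniformly in $r$.
\end{proof}

We now fix $r$ and $\mathcal A$, and define
\[
\Lambda=\{z\in\hat M:\ z\text{ shadows a chain with a cut at }0\}.
\]
The chains with a cut at $0$ form a compact space, on which each $\Psi_k$ depends continuously. So $\Lambda$ is compact. It contains the orbit of every $\bx\in\mathcal A$, as we see by taking a single cut with both frames equal to $\bx$.

By Lemma~\ref{l.graph}(c), each future half determines a stable disk $\Psi(W^s)$, consisting of the points whose forward orbit stays in the boxes $\Psi_k(\mathbb B)$. Each past half determines an unstable disk, consisting of the backward orbits which stay in the boxes. These disks form the compact families $\Gamma^s$ and $\Gamma^u$. Their contraction constants are uniform, since $\Psi_0=\Psi$ and all $\Psi_k$ are $r$-Lipschitz. A stable and an unstable disk meet exactly at the orbit shadowing the spliced chain, transversally and at an interior point.

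\begin{Lemma}
Two disks of the same family are equal or disjoint.
\end{Lemma}

\begin{proof}
Let $z$ lie on two stable disks $\gamma$ and $\gamma'$, and let $z'\in\gamma'$ be at distance $t$ from $z$. Then $\dist(z_k,z_k')\lesssim te^{-\chi k}$. In the charts of $\gamma$ we have $|\Psi_k^{-1}z_k|\le e^{-\chi}$ for $k\ge1$, and $\Psi_k^{-1}$ has Lipschitz constant $O(r^{-1}e^{\lambda k})$. So for small $t$ the orbit of $z'$ stays in the boxes of $\gamma$, that is, $z'\in\gamma$. Thus $\gamma\cap\gamma'$ is open and closed in $\gamma'$. By connectedness and symmetry, $\gamma=\gamma'$. The proof for unstable disks is the same, using $k\le-1$.
\end{proof}

\section{Markov structure and recurrence times}\label{s.markov}

\begin{Proposition}\label{p.young}
$\Lambda$ is a first return Young set.
\end{Proposition}

We check (Y1), (Y2) and (Y3) in turn, and then deduce Theorem~\ref{t.lift}.

\subsection{The first return partition}
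If $z$ shadows a chain, then $\hat f^tz\in\Lambda$ for each cut $t$. The key point is the following converse.

\begin{Lemma}\label{l.overlap}
If $z\in\Lambda$ and $\hat f^nz\in\Lambda$ with $n>0$, then $z$ shadows a chain with cuts at both $0$ and $n$.
\end{Lemma}

\begin{proof}
The orbit $z$ shadows a chain $c$ with a cut at $0$ and a chain $c'$ with a cut at $n$. Let $t$ be the last cut of $c$ in $[0,n]$, and let $t'$ be the first cut of $c'$ in $[t,n]$. If $t=t'$, splice the two chains there. Otherwise put $m=t'-t$, let $\bx$ be the outgoing frame of $c$ at $t$, and let $\by$ be the incoming frame of $c'$ at $t'$. We claim that, for $0\le k\le m$,
\begin{equation}\label{e.over}
\dist(z_{t+k},x_k),\ \dist(z_{t+k},y_{k-m})\ \le\ 2\theta re^{-\lambda\min\{k,m-k\}}.
\end{equation}

If $t+k$ is attached in $c$ to the cut $t$, the first bound follows from \eqref{e.tight}, together with $\dist(x_0,p_0)\le\theta r$ when $k=0$. If not, $t+k$ is attached to the next cut $t^+$ of $c$, and $t^+>n\ge t'$. Both $z_{t'}$ and $z_{t^+}$ lie in $\Psi(\mathbb B)$, so $t^+-t'\ge N$ by \eqref{e.short}. Hence $j(t+k)\ge N+m-k$. Applying \eqref{e.tight}, and \eqref{e.link} for the link of $c$ from $t$ to $t^+$, we get
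\[
\dist(z_{t+k},x_k)\le(1+\theta)re^{-\lambda j(t+k)}\le2\theta re^{-\lambda(m-k)}.
\]
The second bound is symmetric: the cut of $c'$ preceding $t'$, if there is one, is smaller than $t$ and so is at most $t-N$.

Since $4\theta\le1$, \eqref{e.over} shows that $(\bx,\by,m)$ is a link. Form the chain which follows $c$ up to $t$, then this link, and then $c'$ from $t'$ on. By \eqref{e.over} and \eqref{e.box}, $z$ shadows it.
\end{proof}

A \emph{word} of length $n$ is the part of a chain between cuts at $0$ and $n$; it may have further cuts in between. For a word $\omega$, let $\Lambda_\omega$ be the non-empty compact set of orbits shadowing some chain that contains $\omega$ in this position.

\begin{Lemma}\label{l.words}
If $\omega$ and $\omega'$ have the same length $n$, then $\Lambda_\omega$ and $\Lambda_{\omega'}$ are equal or disjoint.
\end{Lemma}

\begin{proof}
Let $z\in\Lambda_\omega\cap\Lambda_{\omega'}$ and $z'\in\Lambda_\omega$. In the charts of $\omega$, both orbits have norm at most $\theta$ at times $0$ and $n$. Lemma~\ref{l.graph}(a) gives $\dist(z_k,z_k')\le2\theta re^{-\chi\min\{k,n-k\}}$ for $0\le k\le n$. Let $q_k'$ and $j'$ refer to $\omega'$. Since $j'(k)\le\min\{k,n-k\}$, \eqref{e.tight} for $z$ yields
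\[
\dist(z_k',q'_k)\le3\theta re^{-\lambda j'(k)}.
\]
By \eqref{e.box}, we may replace $\omega$ by $\omega'$ in the chain of $z'$. So $\Lambda_\omega\subset\Lambda_{\omega'}$, and the reverse inclusion is symmetric.
\end{proof}

Suppose that $z\in\Lambda$ first returns at time $n$. By Lemma~\ref{l.overlap}, $z\in\Lambda_\omega$ for a word $\omega$ of length $n$, which must be a single link. We claim that every $z'\in\Lambda_\omega$ first returns at time $n$. If $z'$ returned at a time $0<m<n$, we could apply Lemma~\ref{l.overlap} on $[0,m]$ and on $[m,n]$ and splice at $m$. This would give $z'\in\Lambda_{\omega'}$ for a word $\omega'$ of length $n$ with a cut at $m$. By Lemma~\ref{l.words} we would have $z\in\Lambda_{\omega'}$, so $z$ would return at time $m$, a contradiction.

Let the $\Lambda_i$ be the distinct sets $\Lambda_\omega$ arising in this way, and let $R_i$ be the length of $\omega$. They are disjoint, they cover the points that return, and $R$ is the first return time. The links of a given length form a compact set. By \eqref{e.tight} and \eqref{e.box}, nearby links of that length define the same set $\Lambda_\omega$. So each value of $R$ occurs finitely often.

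The past half of a chain defining a point of $\Lambda_\omega$ is arbitrary, so $\Lambda_\omega$ is a union of sets $\Lambda\cap\gamma^s$. Deleting $\omega$ from the start of a future half gives a future half, whose disk contains the $f^n$-image of the original one. Appending $\omega$ to a past half with disk $\gamma$ gives a past half, whose disk $\gamma'$ satisfies $\hat f^{-n}\gamma'\subset\gamma$. As the future after $\omega$ is arbitrary, $\hat f^n(\Lambda_\omega\cap\gamma)=\Lambda\cap\gamma'$. This proves (Y1) and the first return property.

\subsection{Bounded distortion}
Consider two orbits lying in the same boxes at times $k$ and $k+1$, with coordinates $v_k,v_k'$ and unstable slopes $S_k,S_k'$. The function $\varphi_k$ is the logarithmic Jacobian of Lemma~\ref{l.graph}(d) plus $\psi_{k+1}-\psi_k$. Here $\psi_k(v,S)$ is the logarithm of the $u$-dimensional volume factor of $D\Psi_k(v)\circ(I,S)$. The condition number of $D\Psi_k$ is $O(e^{\lambda j(k)})$ and $j(k)\le|k|$, so $\psi_k$ has Lipschitz constant $O(e^{\lambda|k|})$. Consequently
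\begin{equation}\label{e.dist}
|\varphi_k(z)-\varphi_k(z')|\lesssim e^{\lambda|k|}\sum_{i=k,k+1}\big(\|S_i-S_i'\|+|v_i-v_i'|^\alpha\big).
\end{equation}

On one unstable disk, for $k\le0$, we have $|v_k-v_k'|\le e^{-\chi|k|}|v_0-v_0'|$ and $\|S_k-S_k'\|\lesssim|v_k-v_k'|^\alpha$. On one stable disk, for $k\ge0$, we have $|v_k-v_k'|\le2e^{-\chi k}$, and Lemma~\ref{l.graph}(d) gives $\|S_k-S_k'\|\lesssim e^{-\alpha\chi k/2}$. So (Y2) holds with $\sigma=e^{-\alpha\chi/4}$.

\subsection{Absolute continuity}
The usual statements of Pesin's theorem \cite{BP} assume an invertible derivative, so we give a proof. It follows the classical plan of comparing small balls at a late time. We may assume $u\ge1$.

Fix $\gamma,\gamma'\in\Gamma^u$. Let $J_n=\exp\sum_{0\le k<n}\varphi_k$ be the Jacobian of $f^n$ along these disks. By (Y2), $J_n/J_n\circ\Theta$ converges uniformly on $\Lambda\cap\gamma$ to a positive continuous function $J$. It suffices to prove that
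\begin{equation}\label{e.ac}
\leb_{\gamma'}(\Theta E)\le\sup_EJ\cdot\leb_\gamma(E)\qquad\text{for compact }E\subset\Lambda\cap\gamma.
\end{equation}
Indeed, (Y3) then follows by regularity of the measures, by subdividing into sets where $J$ is almost constant, and by exchanging $\gamma$ and $\gamma'$.

Put $t=e^{-\chi n/2}$. All terms $o(1)$ below are uniform as $n\to\infty$. For $z\in E$, choose a future half defining its stable disk. Let $\gamma_n(z)\subset\gamma$ and $\gamma_n'(z)\subset\gamma'$ be the sets of points which stay in its boxes up to time $n$. The map $f^n$ sends each of them diffeomorphically onto a disk of the form $\Psi_n(W^u_n)$.

By \eqref{e.tight}, the ball $B(z_n,5t)$ lies well inside $\Psi_n(\mathbb B)$. Within this ball, the tangent planes of each of the two disks vary by $O(e^{2\lambda n}t^\alpha)=o(1)$. On the corresponding preimages, $\log J_n$ varies by $O(ne^{2\lambda n}t^\alpha)=o(1)$, by \eqref{e.dist}. Let $V$ be the volume of a Euclidean $u$-ball of radius $t$.

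For $y\in\gamma$ and $z\in E$, write $y\sim z$ if $\dist(y_k,z_k)<\sqrt t$ for $0\le k\le n$ and $\dist(y_n,z_n)<t$. For large $n$ this is equivalent to requiring $y\in\gamma_n(z)$ and $\dist(y_n,z_n)<t$. One implication uses \eqref{e.tight} and \eqref{e.box}, and the other uses backward contraction in the charts. Therefore
\begin{equation}\label{e.ac1}
\leb_\gamma\{y:y\sim z\}=(1+o(1))\,V/J_n(z).
\end{equation}

Now fix $y$, let $E_y=\{z\in E:y\sim z\}$, and suppose $z,z'\in E_y$. Then $z'\in\gamma_n(z)$ and $J_n(z')=(1+o(1))J_n(z)$. Also $\dist((\Theta z')_k,z'_k)\le2\theta re^{-\chi k}$. So in the charts of $z$, for $0\le k\le n$,
\[
\dist((\Theta z')_k,q_k)\le3\theta re^{-\lambda j(k)}+2\sqrt t\le4\theta re^{-\lambda j(k)} .
\]
Thus $\Theta z'\in\gamma_n'(z)$, and $(\Theta z')_n$ is within $(1+o(1))t$ of $y_n$. It follows that
\begin{equation}\label{e.ac2}
\leb_{\gamma'}(\Theta E_y)\le(1+o(1))\,V/J_n(\Theta z).
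\end{equation}

Let $m^*$ be the pull-back of $\leb_{\gamma'}$ by $\Theta$, and let $O_n$ be the set of points of $\gamma$ within $\sqrt t$ of $E$. By \eqref{e.ac1}, Fubini's theorem and \eqref{e.ac2},
\[
m^*(E)=\frac{1+o(1)}V\int_{O_n}\int_{E_y}J_n\,dm^*\,d\leb_\gamma(y)\le(1+o(1))\sup_EJ\cdot\leb_\gamma(O_n).
\]
Letting $n\to\infty$ gives \eqref{e.ac}, and completes the proof of Proposition~\ref{p.young}.

\subsection{Integrability of the inducing times}

\begin{proof}[Proof of Theorem~\ref{t.lift}]
Consider the countably many spaces $\mathcal F(u,1/i,\ell)$ with $i,\ell$ positive integers. In each of them, the frames with non-periodic base point are covered by countably many of the neighbourhoods $\mathcal A$, by Lindel\"of's theorem. The associated sets $\Lambda$ form our family.

Let $\mu$ be as in the statement. Being ergodic and non-atomic, it gives no mass to periodic points. By Proposition~\ref{p.frames}, $\hat\mu(\Lambda)>0$ for some $\Lambda$ in the family, with $u$ equal to the number of positive exponents. Since $F$ is the first return map, it preserves the normalized restriction $\nu$ of $\hat\mu$ to $\Lambda$. Kac's theorem gives $\int R\,d\nu=1/\hat\mu(\Lambda)$ and \eqref{e.lift}.

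Suppose that $\mu$ is SRB. The disks of $\Gamma^u$ through typical points are local unstable manifolds. By (Y3), the sets $\Lambda\cap\gamma$ therefore have positive volume, and the projection $\bar\nu$ of $\nu$ to $Y$ is absolutely continuous with respect to $m$, in the notation of \S\ref{s.easy}. By recurrence, $\bar\nu(Y_\infty)=1$, so $m(Y_\infty)>0$. Lemma~\ref{l.folk} shows that $R$ is defined $m$-almost everywhere, and that $\bar F$ has an ergodic invariant probability with density bounded below. This probability must be $\bar\nu$. Hence $\int R\,dm<\infty$, and $\Lambda$ is a Young structure generating $\mu$.
\end{proof}

\section{Inducing on a ball in the expanding case}\label{s.ball}

We prove Theorem~\ref{t.ball}. By \cite[\S1.4]{ADL}, only its last assertion needs proof. We use the selection procedure and the satellite sets of \cite[\S4]{ADL}, with returns to $\Lambda$ in place of hyperbolic times.

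Let $\mu$ be ergodic, expanding and absolutely continuous, and take $\Lambda$ as above with $\hat\mu(\Lambda)>0$. Since $s=0$, every unstable disk is parametrized by $\Psi(\mathbb B)$. Let $\mathcal G_n$ be the set of maps $z_0\mapsto z_{-n}$ along these disks. Each $g\in\mathcal G_n$ is an inverse branch of $f^n$ with $\|Dg\|\le C\sigma^n$. By (Y2), $\log|\det Dg|$ is $\alpha$-H\"older with a uniform constant. Moreover $f^k\circ g\in\mathcal G_{n-k}$ for $k<n$. Two inverse branches of $f^n$ on a ball are equal or have disjoint images, because the set where they agree is open and closed.

Choose a non-periodic point $p$ in the support of the projection of $\hat\mu|\Lambda$ to $M$. Take $\Delta=B(p,\delta)$ and $\Delta'=B(p,2\delta)\subset\Psi(\mathbb B)$. For small $\delta$, no point of $\Delta'$ returns to $\Delta'$ before a time $N'$ satisfying $2C\sigma^{N'}<1$.

By induction on $n$, \emph{select} $g\in\mathcal G_n$ if $g(\Delta)\subset\Delta$ and $g(\Delta)$ is disjoint from $h(\Delta)$ for every selected branch $h$ of smaller length. Branches which agree on $\Delta$ are identified. Put $R=n$ on the selected sets $g(\Delta)$, and $R=\infty$ elsewhere. These sets are open and disjoint, and $F=f^R$ has the required expansion and distortion on them.

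Call $n$ a \emph{good time} for $z\in\Delta$ if $z\in g(\Delta)$ for some $g\in\mathcal G_n$. Let $S(z)$ be the number of good times smaller than $R(z)$.

\begin{Lemma}\label{l.sat}
$\int_\Delta S\,d\leb<\infty$.
\end{Lemma}

\begin{proof}
Let $n<R(z)$ be a good time, with branch $g$. Then $g$ was not selected. So the connected set $g(\Delta)$ meets $h(\partial\Delta)$, where $h$ is either a selected branch of length $k<n$ or the identity, with $k=0$. Thus $g'=f^k\circ g$ sends a point of $\Delta$ to $\partial\Delta$, which forces $n-k\ge N'$. It follows that
\[
g'(\Delta)\subset A_{n-k}:=\{x:\dist(x,\partial\Delta)\le2C\delta\sigma^{n-k}\}\subset\Delta'.
\]
The branches $g$ and $h\circ g'$ agree at a point, hence on $\Delta$, and so $z\in h(A_{n-k})$. By bounded distortion, $\leb(h(A_i))\le C'\sigma^i\leb(h(\Delta))$. Summing over $i\ge N'$ and over $h$, we get
\[
\int_\Delta S\,d\leb\le\frac{C'}{1-\sigma}\Big(\leb(\Delta)+\sum_{h\text{ selected}}\leb(h(\Delta))\Big)\le\frac{2C'}{1-\sigma}\leb(\Delta).\qedhere
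\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ball}]
If $z_0\in\Delta$, $\hat f^nz\in\Lambda$ and $z_n\in\Delta$, then $n$ is a good time for $z_0$. By Birkhoff's theorem there is $\vartheta>0$ such that the good times of $\mu$-almost every point of $\Delta$ have lower density at least $\vartheta$. Lemma~\ref{l.sat} and $\mu\ll\leb$ then give $R<\infty$ at $\mu$-almost every point of $\Delta$. By invariance of $\mu$, all iterates of $F$ are defined at $\mu$-almost every point of $\Delta$, hence on a set of positive volume. By Lemma~\ref{l.folk}, the selected sets partition $\Delta$ mod $0$, and $F$ has an ergodic invariant probability $\nu$ with density bounded away from $0$ and $\infty$.

Choose a point $z\in\Delta$ typical for both $\mu$ and $\nu$, and let $T_k=\sum_{i<k}R(F^iz)$. If $n\in(T_i,T_{i+1}]$ is good for $z$, then $n-T_i$ is good for $F^iz$. So $z$ has at most $\sum_{i<k}(S(F^iz)+1)$ good times up to $T_k$. Dividing by $k$ and letting $k\to\infty$ gives
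\[
\vartheta\int R\,d\nu\le1+\int S\,d\nu<\infty .
\]
Thus $F$ is a GMY structure. The ergodic measure it generates dominates a multiple of $\leb|\Delta$. It is therefore not singular with respect to $\mu$, and so equals $\mu$.
\end{proof}

\end{document}
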